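\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\gr}{gr}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
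\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Had}{\mathscr{H}^{\mathrm{ad}}}
\newcommand{\Hqf}{\mathscr{H}^{\mathrm{qfin}}}

\begin{document}

\title{Hilbert stacks of adequately proper families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an algebraic stack with affine stabilizers whose diagonal is
quasi-compact and separated. We prove that the flat families of stacks with a
proper adequate moduli space and a quasi-finite representable morphism to $X$
form an algebraic stack. The base is arbitrary and $X$ need not be of finite
type. The Hilbert stack of Hall and Rydh is the open substack of families with
finite stabilizers. We also show that, for stacks of finite type with affine
diagonal, adequate moduli spaces are \'etale-locally quotients of affine
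schemes by general linear groups.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be an algebraic stack over a scheme $S$. Assume that its stabilizers
are affine and that its diagonal is quasi-compact and separated. The Hilbert
stack $\Hqf_{X/S}$ classifies proper flat families together with a quasi-finite
representable morphism to $X$. Hall and Rydh proved that it is algebraic, first
for $X$ locally of finite presentation~\cite{HR14} and then in
general~\cite[Thm.~A]{HR15}.

A proper stack with affine stabilizers has finite stabilizers. For this reason,
$\Hqf_{X/S}$ only depends on the open substack $X^{\mathrm{qfin}}\subseteq X$
where the stabilizers are finite. It is empty for $B\GL_d$ and for the stack of
vector bundles of rank $d>0$ on a curve. To see the rest of $X$, one has to
allow families that are complete in the sense of geometric invariant theory.

We call a stack \emph{adequately proper} if it has a proper adequate moduli
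space~\cite{Alp14} over which it is \'etale-locally of the form
$[\Spec R/\GL_d]$; see Definition~\ref{D:ap}. Let $\Had_{X/S}$ be the stack
whose objects over an $S$-scheme $T$ are the quasi-finite representable
morphisms $Z\to X\times_ST$ such that $Z\to T$ is flat and adequately proper.
Our main result is that this larger stack is algebraic under the hypotheses of
Hall and Rydh.

\begin{theoremalpha}\label{T:A}
Let $X$ be an algebraic stack over a scheme $S$. Assume that $X$ has affine
stabilizers and that the diagonal of $X\to S$ is quasi-compact and separated.
\begin{enumerate}
\item $\Had_{X/S}$ is an algebraic stack. It is locally of finite presentation
  over $S$ if $X$ is.
\item $\Hqf_{X/S}$ is an open substack of $\Had_{X/S}$.
\item If the diagonal of $X\to S$ is affine or quasi-finite, then the diagonal
  of $\Had_{X/S}\to S$ is quasi-affine.
\end{enumerate}
\end{theoremalpha}

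Since $\Hqf_{X/S}=\Had_{X^{\mathrm{qfin}}/S}$, this
contains~\cite[Thm.~A~(ii)]{HR15}. None of the three hypotheses on $X$ can be
removed (Remark~\ref{R:sharp}). The results of~\cite{HR15} on stacks of sheaves
are not considered here.

For an example, let a reductive group $G$ act on a variety $Y$ and take
$X=[Y/G]$. Every equivariant quasi-finite morphism $Y'\to Y$, where $Y'$ is the
semistable locus of a linearized projective $G$-scheme, gives a point of
$\Had_X$. The closest earlier results on families with infinite stabilizers are
the multigraded Hilbert scheme~\cite{HS04}, the invariant Hilbert
scheme~\cite{AB05} and their generalizations in~\cite{Sta16} and~\cite{AHR}.
These parameterize closed substacks of a stack that has a good moduli space. In
Theorem~\ref{T:A}, the stack $X$ need not have any moduli space and no group is
assumed to be linearly reductive.

Our second result shows that, over an excellent base, a stack of finite type is
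adequately proper exactly when it has affine diagonal and a proper adequate
moduli space.

\begin{theoremalpha}\label{T:B}
Let $Z$ be an algebraic stack with affine diagonal, of finite type over an
excellent ring, and let $Z\to M$ be an adequate moduli space.
\begin{enumerate}
\item \'Etale-locally on $M$, the stack $Z$ is of the form $[\Spec R/\GL_d]$.
\item If $M$ is the spectrum of a complete local ring and $Z_n$ is the $n$th
  infinitesimal neighborhood of the closed point of $Z$, then
  $\Coh(Z)\to\varprojlim_n\Coh(Z_n)$ is an equivalence.
\end{enumerate}
\end{theoremalpha}

For good moduli spaces, Theorem~\ref{T:B} is due to Alper, Hall and
Rydh~\cite{AHR}. For quotients by reductive groups, (ii) was conjectured by
Alper, Hall and Lim, who proved special cases~\cite{AHL}.

The main problem in the proof of Theorem~\ref{T:A} is to algebraize formal
families. It has a local and a global part. Locally on the moduli space, the
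difficulty is that reductive groups have higher cohomology in positive
characteristic. We show that the cohomology of a given coherent sheaf can be
killed, in degrees $1$ and $2$, by tensoring with the endomorphisms of a
representation (Theorem~\ref{T:vanishing}). The proof uses Steinberg modules,
as does Haboush's proof of Mumford's conjecture~\cite{Hab75}, and the
finiteness theorem of Touz\'e and van der Kallen~\cite{TvdK}. With this in
hand, one can follow the strategy of~\cite{AHR}.

Globally, the difficulty is that the formal moduli space neither carries a
polarization nor maps to $X$. We cover it by a projective scheme, using
flatification as in~\cite{HR14} together with a dimension count, and then apply
Artin's theorem on contractions~\cite{Art70}. Related algebraization theorems
for formal spaces have been proved by McQuillan~\cite{McQ}. Finally, we pass to
stacks that are not of finite type by the method of~\cite{HR15}, using Rydh's
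approximation theorem~\cite{Ryd23}.

\subsection*{Conventions}
We follow~\cite{SP}, except that stacks of finite type over a noetherian base
are understood to be quasi-separated. We write $\Gamma(Z)$ for
$\Gamma(Z,\sO_Z)$. We freely use that adic completions of excellent rings are
excellent~\cite{KS21}, and Popescu's theorem that a regular homomorphism is a
filtered colimit of smooth ones~\cite[Tag 07GC]{SP}.

\section{Vanishing}

A stack $Z$ is \emph{adequately affine} if $Z\to\Spec\Gamma(Z)$ is an adequate
moduli space. It is \emph{fundamental} if $Z=[\Spec R/G]$ with $G=\GL_d$ for
some~$d$. A \emph{representation} is a non-zero representation of $G$ on a free
$\ZZ$-module of finite rank. We use the same symbol for the associated vector
bundle on $Z$. Every quasi-coherent sheaf of finite type on $[\Spec R/G]$ is a
quotient of a representation. The following known results will be used
throughout.

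\begin{itemize}
\item[(F1)] An adequate moduli space $\pi\colon Z\to M$ is surjective and
  universally closed, and every geometric fiber has exactly one closed point.
  It commutes with flat base change on $M$, and with arbitrary base change up
  to a universal homeomorphism. If $Z$ is of finite type over a noetherian
  ring, then so is $M$, and $\pi_*$ preserves coherence. Fundamental stacks are
  adequately affine, and so is every stack that is affine over an adequately
  affine stack. An adequately affine algebraic space is affine.
  See~\cite[\S\S4--6, 9]{Alp14}.
\item[(F2)] A gerbe over a field, with affine geometric stabilizer $H$, is
  fundamental if and only if it is adequately affine, if and only if
  $H^0_{\mathrm{red}}$ is reductive~\cite{Hab75,Ric77,Alp14}. A fundamental
  stack of finite type over a noetherian ring that has finite stabilizers is
  proper over its moduli space~\cite[Thm.~8.3.2]{Alp14}.
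\item[(F3)] If $Z$ is fundamental and of finite type over a noetherian ring,
  and $F$ is coherent, then every $H^i(Z,F)$ is a finite $\Gamma(Z)$-module
  \cite{TvdK}, \cite[Thm.~10.5]{vdK15}.
\item[(F4)] Let $f$ be a morphism from a fundamental stack to a stack with
  quasi-compact and separated diagonal. If $f$ is representable on a closed
  substack, then it is representable on an open neighborhood of that
  substack~\cite[\S5]{AHR}.
\item[(F5)] Let $Z$ be a noetherian and locally excellent stack and let $Z_n$
  be the infinitesimal neighborhoods of a closed substack. If
  $\Coh(Z)=\varprojlim\Coh(Z_n)$, then $\Hom(Z,X)=\varprojlim\Hom(Z_n,X)$ for
  every noetherian stack $X$ with affine stabilizers~\cite[Thm.~1.1]{HR19}.
\end{itemize}

We note two consequences of (F1). If the stabilizers of an adequately affine
stack act faithfully on a vector bundle, then its frame bundle is affine, so
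the stack is fundamental. Also, a representable morphism from an adequately
affine stack to a stack with affine diagonal is affine.

Let $\nabla(\lambda)$ be the induced representation of $G$ with highest
weight~$\lambda$ and let $\rho=(d-1,\dots,1,0)$. Given a prime $p$, we put
$\St_r=\nabla((p^r-1)\rho)$. In characteristic $p$ this is the Steinberg
module. It is simple, hence also a Weyl module~\cite[II.3.18]{Jan03}. The next
lemma is standard.

\begin{lemma}\label{L:steinberg}
Let $k$ be a field of characteristic $p$ and let $Z=[\Spec R/G]$ be a stack
over $k$. A short exact sequence of vector bundles on $Z$ splits after
tensoring with $\St_r$, for all sufficiently large $r$.
\end{lemma}

\begin{proof}
The class of the sequence lies in $H^1(G_k,N)$ for some $G_k$-module $N$, and
so comes from $H^1(G_k,N_0)$ for a finite-dimensional submodule $N_0$. The
class of the tensored sequence is its image under $N\to\End(\St_r)\otimes N$.
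It is thus enough to see that $\Ext^1_{G_k}(\St_r,\St_r\otimes N_0)=0$. For
large $r$, the weight $(p^r-1)\rho+\mu$ is dominant for every weight $\mu$ of
$N_0$. By the tensor identity and Kempf's vanishing theorem,
$\St_r\otimes N_0$ is then filtered by the modules $\nabla((p^r-1)\rho+\mu)$.
There are no non-trivial extensions of a Weyl module by such
modules~\cite[II.4.13]{Jan03}.
\end{proof}

The lemma kills one cohomology class at a time. To lift an object through
infinitely many thickenings, we need to kill entire cohomology groups.

\begin{theorem}\label{T:vanishing}
Let $Z=[\Spec R/G]$ be of finite type over a field $k$ and let $F$ be a
coherent sheaf on $Z$. There exists a representation $V$ such that
$H^i(Z,\End(V)\otimes F)=0$ for $i=1,2$.
\end{theorem}

\begin{proof}
In characteristic zero any $V$ will do, so let $k$ have characteristic~$p$. Let
$\mathbf{B}\subseteq G_k$ be a Borel subgroup with unipotent radical
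$\mathbf{U}$, let $w_0$ be the longest element of the Weyl group, and let
\[
C=\bigoplus_{m\geq0}\nabla(m\rho)\otimes\nabla(-mw_0\rho)\otimes k .
\]
This is the section ring of an ample equivariant line bundle on
$(G_k/\mathbf{B})^2$. Its component of degree $p^r-1$ is $\End(\St_r)\otimes k$.
Give $R'=R\otimes_kC$ the grading from $C$.

Let $f\in R'^G$ be homogeneous of positive degree and let
$Z_f=[\Spec R'_f/G]$. We claim that, for all sufficiently large $s$,
\begin{equation}\label{E:acyclic}
H^i(Z_f,\St_s\otimes F')=0
\quad\text{for all $i>0$ and all quasi-coherent $F'$.}
\end{equation}
There is an equivariant morphism $\Spec R'_f\to\Proj C\to G_k/\mathbf{B}$.
Pulling back $G_k/\mathbf{U}\to G_k/\mathbf{B}$ gives a torsor
$\tau\colon Z'\to Z_f$ under a split torus. The stack $Z'$ is affine over $BG$
and has unipotent stabilizers. By (F2), the stabilizers of its closed points
are finite. By semicontinuity, all its stabilizers are finite, so $Z'$ is
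proper over $\Spec\Gamma(Z')$. Hence there is an affine \'etale covering of
$\Spec\Gamma(Z')$ such that the base change $Z''$ of $Z'$ admits a finite flat
surjection $v$ from an affine scheme~\cite{KM97}.

By Lemma~\ref{L:steinberg}, applied to the subbundle
$\sO_{Z''}\subseteq v_*\sO$, the bundle $\St_s$ is a direct summand of
$\St_s\otimes v_*\sO$ for large $s$. For any quasi-coherent $F''$ on $Z''$, the
sheaf $\St_s\otimes F''$ is then a summand of $v_*v^*(\St_s\otimes F'')$ and
has no higher cohomology. By flat base change, the same holds on $Z'$. Since
$F'$ is a summand of $\tau_*\tau^*F'$, the claim follows.

Choose $s$ such that~\eqref{E:acyclic} holds for every $f$ in a finite set of
homogeneous generators of the ideal $(R'^G)_+$. For $i=1,2$, the graded
$R'^G$-module $H^i(Z,\End(\St_s)\otimes F\otimes_kC)$ is finitely generated by
(F3). By~\eqref{E:acyclic} it is annihilated by a power of $(R'^G)_+$. It
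therefore vanishes in degree $p^r-1$ for large $r$, and we can take
$V=\St_s\otimes\St_r$.
\end{proof}

\section{Completions}

In this section we prove Theorem~\ref{T:B}. Let $Z$ be a fundamental stack of
finite type over the noetherian ring $B=\Gamma(Z)$. Let $I\subseteq\sO_Z$ be an
ideal, let $J=\Gamma(Z,I)$ and let $Z_n=V(I^{n+1})$.

If $F$ is coherent, then (F1) and (F3), applied to the Rees algebra, show that
$\bigoplus_nH^i(Z,I^nF)$ is a finite module over the finitely generated graded
$B$-algebra $\bigoplus_n\Gamma(Z,I^n)$. For every graded submodule
$\bigoplus K_n$ there is thus an $e\geq1$ such that
$K_{n+e}=\Gamma(Z,I^e)K_n$ for large $n$. In particular:
\begin{equation}\label{E:rees}
\text{the image of $K_{n+e}$ in $H^i(Z,I^nF)$ lies in $JK_n$ for large $n$.}
\end{equation}

We say that $(Z,I)$ is a \emph{complete pair} if, in addition, $B$ is excellent
and $J$-adically complete and $Z_0$ is of finite type over a field. Then every
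closed point of $Z$ lies in $Z_0$, by (F1).

\begin{proposition}\label{P:complete}
If $(Z,I)$ is a complete pair, then $\Coh(Z)=\varprojlim\Coh(Z_n)$.
\end{proposition}

\begin{proof}
Full faithfulness is proved as in~\cite[III.4.1]{EGA}, cf.~\cite{AHL}. Let $F$
be coherent and let $K_n$ be the kernel of $H^1(Z,I^nF)\to H^1(Z,F)$. We have
exact sequences
\[
0\to\Gamma(Z,F)/\Gamma(Z,I^nF)\to\Gamma(Z,F/I^nF)\to K_n\to0 .
\]
As $K_n$ is annihilated by $J^n$ and $\bigoplus K_n$ is finitely generated, a
single power of $J$ annihilates every $K_n$. By~\eqref{E:rees}, the system
$(K_n)$ is pro-zero and the filtration $\Gamma(Z,I^nF)$ defines the $J$-adic
topology. Thus $\Gamma(Z,F)=\varprojlim\Gamma(Z,F/I^nF)$. This gives full
faithfulness, since coherent sheaves have presentations by vector bundles.

Let $(F_n)$ be an object of the abelian category $\varprojlim\Coh(Z_n)$. Choose
a surjection $E\to F_0$ from a representation. The module
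$\gr F=\bigoplus I^nF_n$ is coherent on the fundamental stack
$\Spec_{Z_0}(\gr_I\sO_Z)$, which is of finite type over a field.
Theorem~\ref{T:vanishing} gives a representation $V$ with
$H^1(Z_0,\End(V)\otimes E^\vee\otimes\gr F)=0$. The surjection
$\End(V)\otimes E\to E\to F_0$ defined by the trace therefore lifts to a
compatible family of surjections onto the $F_n$. Repeating this with the
kernel, we present $(F_n)$ as the cokernel of a map between completions of
vector bundles. That map is algebraic by full faithfulness.
\end{proof}

Below, $E_0$ denotes the direct sum of the trivial and the standard
representation of $G$. For every representation $V$, the representation
$V\otimes E_0$ is faithful.

\begin{proposition}\label{P:effective}
Let $A$ be a complete local noetherian ring with residue field $k$. Let
$Z_0\subseteq Z_1\subseteq\cdots$ be closed immersions of stacks of finite type
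over $A$ such that $Z_m$ is the $m$th infinitesimal neighborhood of $Z_0$ in
$Z_n$ for all $m\leq n$. If $Z_0$ is a fundamental stack over $k$, then the
sequence comes from a complete pair $(Z,I)$ over $A$.
\end{proposition}

\begin{proof}
Let $I_n$ be the ideal of $Z_0$ in $Z_n$. The $\sO_{Z_0}$-algebra
$\mathcal{A}=\bigoplus I_n^n$ is finitely generated. By
Theorem~\ref{T:vanishing}, there is a representation $V$ with
$H^2(Z_0,\End(V\otimes E_0)\otimes\mathcal{A})=0$. Hence $V\otimes E_0$ lifts
to a compatible family of vector bundles on the $Z_n$. Their frame bundles are
thickenings of an affine scheme, hence affine. After changing $G$, we thus have
compatible presentations $Z_n=[\Spec R_n/G]$.

Choose a representation $E$ and an equivariant map $E\to R_1$ whose image
generates the $A$-algebra $R_1$. As in the previous proof, this map lifts to
all the $R_n$ once $E$ is replaced with $\End(V')\otimes E$ for a suitable
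$V'$. Let $P=\Sym_A(E\otimes A)$. The maps $P\to R_n$ are surjective, since
they are so modulo the square of a nilpotent ideal.

Let $I_P$ be the kernel of $P\to R_0$, let $B'$ be the completion of $P^G$
along $I_P^G$, and let $P'=P\otimes_{P^G}B'$. Then $[\Spec P'/G]$ and $I_PP'$
form a complete pair. By Proposition~\ref{P:complete}, the $Z_n$ come from a
closed substack $Z\subseteq[\Spec P'/G]$. By (F1), the morphism
$\Spec\Gamma(Z)\to\Spec B'$ is finite and injective. It follows that
$(Z,I_P\sO_Z)$ is a complete pair.
\end{proof}

\begin{lemma}\label{L:thick}
Let $Z$ be a stack of finite type over a noetherian ring and let
$Z_0\subseteq Z$ be defined by a square-zero ideal $K$. If $Z_0$ is
fundamental, then $Z$ is fundamental Zariski-locally on $\Spec\Gamma(Z_0)$.
\end{lemma}

\begin{proof}
Let $\fn\subseteq\Gamma(Z_0)$ be a maximal ideal. By Theorem~\ref{T:vanishing},
there is a representation $V$ such that $F=\End(V\otimes E_0)\otimes K$
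satisfies $H^2(Z_0,\gr_\fn F)=0$. Then $H^2(Z_0,\fn^jF)\to H^2(Z_0,F)$ is
surjective for every $j$. By~\eqref{E:rees} and Nakayama's lemma, $H^2(Z_0,F)$
vanishes on an affine neighborhood of $\fn$. Over this neighborhood,
$V\otimes E_0$ lifts to $Z$, and the lift has an affine frame bundle.
\end{proof}

The following argument goes back to Luna.

\begin{lemma}\label{L:finite}
Let $B$ be a complete local noetherian ring and let $Z'$ be an adequately
affine stack of finite type over $B$ such that $\Gamma(Z')$ is finite over $B$.
Let $g\colon Z\to Z'$ be affine and quasi-finite. If $Z$ is connected and the
image of $g$ contains a closed point of $Z'$, then $g$ is finite.
\end{lemma}

\begin{proof}
By Zariski's main theorem~\cite[Thm.~16.5]{LMB}, $Z$ is a dense open substack
of a stack $\overline{Z}$ that is finite over $Z'$. The ring
$\Gamma(\overline{Z})$ is finite over $B$ and has connected spectrum, so it is
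local. Thus $\overline{Z}$ has only one closed point. A point of $Z$ above a
closed point of $Z'$ is closed in $\overline{Z}$. Hence $Z=\overline{Z}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
By Popescu's theorem and Proposition~\ref{P:complete}, it is enough to prove
that $Z$ is fundamental when $M=\Spec A$ for a complete local ring $(A,\fm)$.
Let $Z_0=V(I)$ be the residual gerbe of the closed point. It is fundamental by
(F2). Proposition~\ref{P:effective} gives a complete pair
$(\widehat{Z},\widehat{I})$, and $B=\Gamma(\widehat{Z})$ is a complete local
ring whose residue field is finite over $A/\fm$.

By (F5), there is a morphism $\varphi\colon\widehat{Z}\to Z$ that is the
identity on every $Z_n$. It is representable by (F4), and hence affine. We have
$I\sO_{\widehat{Z}}=\widehat{I}$ by Nakayama's lemma, that is,
$\varphi^{-1}(Z_0)=Z_0$. The morphism
$\psi\colon\widehat{Z}\to Z\otimes_AB$ is affine and of finite type. It is
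quasi-finite at the closed point and hence everywhere. By Lemma~\ref{L:finite},
it is finite.

Let $\mathfrak{p}\subseteq B$ be a prime above $\fm$. The fiber of
$\widehat{Z}$ over $\mathfrak{p}$ has non-empty closed image in
$Z\otimes_A\kappa(\mathfrak{p})$. By (F1), this image meets
$Z_0\otimes_A\kappa(\mathfrak{p})$. As $\varphi^{-1}(Z_0)=Z_0$, the ideal
$\mathfrak{p}$ is maximal. It follows that $B$ is finite over $A$ and that
$\varphi$ is finite. Since $\varphi$ is an isomorphism over every $Z_n$, it is
an isomorphism near the closed point, hence an isomorphism.
\end{proof}

We end this section with a substitute for Zariski's main theorem. Note that the
morphism $f$ is not assumed to be separated.

\begin{lemma}\label{L:etale}
Let $B$ be a complete local noetherian ring and let $f\colon Z\to N$ be a
quasi-finite representable morphism between normal stacks of finite type
over~$B$. Assume that $Z$ is fundamental, that $\Gamma(Z)$ is finite over $B$,
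and that $N$ has separated diagonal and affine stabilizers. If $f$ restricts to
an open immersion on a dense open substack of $Z$, then $f$ is \'etale.
\end{lemma}

\begin{proof}
We may assume that $Z$ is connected. Let $z$ be its closed point. After
shrinking $N$, the point $x=f(z)$ is closed. The stabilizer of $z$ has finite
index in that of $x$, so the residual gerbe of $x$ is fundamental by (F2).
Proposition~\ref{P:effective}, (F5) and (F4) give a complete pair
$\widehat{N}$ and a representable morphism $\widehat{N}\to N$ that identifies
the infinitesimal neighborhoods of $x$. By Proposition~\ref{P:complete} and
(F5), the morphism $f$ lifts to $g\colon Z\to\widehat{N}$. This is affine and
quasi-finite, hence finite by Lemma~\ref{L:finite}.

Let $U\to N$ be a smooth presentation and let $u\in U$ lie above $x$. The
complete local rings of $U$ and $U\times_N\widehat{N}$ at $u$ agree. By
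excellence, $\widehat{N}$ is normal at its closed point, so it is normal and
integral. By the dimension formula, the local rings of $U\times_NZ$ above $u$
have the same dimension as $\sO_{U,u}$. Hence $g$ is dominant. It is also
generically a monomorphism, because $f$ is. We conclude that $g$ is an
isomorphism. Thus $f$ is \'etale at $z$ and therefore everywhere.
\end{proof}

\section{Adequately proper morphisms}

Adequate moduli spaces do not commute with base change, so we allow some
freedom in the following definition.

\begin{definition}\label{D:ap}
Let $T$ be a scheme. A morphism $Z\to T$ of finite presentation is
\emph{adequately proper} if, \'etale-locally on $T$, it factors through a
proper and finitely presented algebraic space $M\to T$ with the following
property: $M$ has an \'etale covering by affine schemes $\Spec B$ such that
$Z_B=Z\times_M\Spec B$ is fundamental and $\Gamma(Z_B)$ is integral over $B$.
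\end{definition}

Adequately proper morphisms have affine diagonal. By (F1), they are universally
closed and stable under base change. If $T$ is noetherian, then we can replace
$M$ with the spectrum of the direct image of $\sO_Z$. These spaces glue over
$T$ by uniqueness~\cite[Thm.~7.2.1]{Alp14}, so $Z$ has a proper adequate moduli
space.

The property descends from a limit of affine schemes to a finite stage. This is
standard~\cite[App.~B]{Ryd15}, except for the integrality. For that, write
$Z_B=Z_{B_0}\otimes_{B_0}B$, where $B$ is the colimit of finitely generated
rings $B_\lambda$. The algebra $\Gamma(Z_{B_0})$ is finitely generated, and
integral equations for its generators hold in $\Gamma(Z_{B_\lambda})$ for some
$\lambda$. Moreover, $\Gamma(Z_{B_\lambda})$ is integral over
$\Gamma(Z_{B_0})\otimes_{B_0}B_\lambda$ by (F1).

It follows that a finitely presented morphism is proper with finite diagonal if
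and only if it is adequately proper with finite stabilizers. Indeed, we may
assume that $T$ is of finite type over $\ZZ$. One implication is then (F2). The
other follows from Theorem~\ref{T:B}, because the Keel--Mori coarse space is an
adequate moduli space~\cite[\S8]{Alp14}.

\begin{lemma}\label{L:nil}
Let $Z\to T$ be of finite presentation and let $T_0\subseteq T$ be defined by a
nilpotent ideal. If $Z_0=Z\times_TT_0$ is adequately proper over $T_0$, then
$Z$ is adequately proper over $T$.
\end{lemma}

\begin{proof}
We may assume that $T$ is affine and noetherian and that the ideal has square
zero. Let $M_0$ be the adequate moduli space of $Z_0$. If $U_0\to M_0$ is
\'etale, then $Z_0\times_{M_0}U_0$ lifts uniquely to an \'etale $Z$-stack
$Z_U$. By Lemma~\ref{L:thick}, there is an affine \'etale covering $U_0$ for
which $Z_U$ is fundamental. Let $U=\Spec\Gamma(Z_U)$.

By (F1), the morphism $U_0\to U$ is a finite universal homeomorphism. Thus
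every affine \'etale $U_0'\to U_0$ comes from a unique affine \'etale
$U'\to U$, and $Z_{U'}=Z_U\times_UU'$ has moduli space $U'$. Applying this to
the \v{C}ech nerve of $U_0\to M_0$ gives an \'etale equivalence relation on
$U$. Its quotient $M$ is of finite type and receives a morphism from $Z$. It is
proper, since $M_0\to M$ is a universal homeomorphism.
\end{proof}

The duality argument in the next lemma is taken from~\cite{Hal14}.

\begin{lemma}\label{L:ext}
Let $B$ be a finitely generated ring, let $p\colon Z\to\Spec B$ be flat and
adequately proper, and let $K\in D^-_{\mathrm{coh}}(Z)$. There is a complex
$L\in D^-_{\mathrm{coh}}(B)$ with functorial isomorphisms
$\Ext^i_Z(K,p^*N)\cong\Ext^i_B(L,N)$ for all $B$-modules $N$.
\end{lemma}

\begin{proof}
Coherent sheaves on $Z$ have finite cohomology over $B$, by (F3) and the
properness of the moduli space. Let $\omega$ be a dualizing complex for $B$ and
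let $\mathbb{D}=\RHom_B(-,\omega)$. Then $\RHom_Z(K,p^*\omega)$ lies in
$D^+_{\mathrm{coh}}(B)$, so it equals $\mathbb{D}L$ for some
$L\in D^-_{\mathrm{coh}}(B)$. If $N$ is finite, then $N=\mathbb{D}\mathbb{D}N$
and the flatness of $p$ gives
\[
\RHom_Z(K,p^*N)=\RHom_B(\mathbb{D}N,\mathbb{D}L)=\RHom_B(L,N).
\]
The general case follows by passing to filtered colimits.
\end{proof}

\begin{corollary}\label{C:weil}
Let $p\colon Z\to T$ be flat and adequately proper. If $W\to Z$ is affine
(resp.\ quasi-affine), then so is the Weil restriction $p_*W\to T$.
\end{corollary}

\begin{proof}
We may assume that $T$ is affine. For quasi-coherent $F$ on $Z$, the functor
$T'\mapsto\Hom(F_{T'},\sO_{Z_{T'}})$ is an affine $T$-scheme. Indeed, $F$ is a
filtered colimit of finitely presented sheaves, so we may assume that $T$ is of
finite type over $\ZZ$ and that $F$ is coherent. Lemma~\ref{L:ext} with $K=F$
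then identifies the functor with $\Spec\Sym H^0(L)$.

We conclude as in~\cite[Thm.~2.3]{HR15}. If $W=\Spec_Z\mathcal{A}$, then a
linear map $\mathcal{A}\to\sO_Z$ is a homomorphism of algebras when two maps
$\sO_Z\to\sO_Z$ and $\mathcal{A}\otimes\mathcal{A}\to\sO_Z$ vanish. These are
closed conditions. If $W\subseteq Z$ is a quasi-compact open substack, then
$p_*W$ is the complement of the closed constructible set
$p(Z\smallsetminus W)$. The quasi-affine case is a combination of these two.
\end{proof}

\section{Formal spaces}

Let $(A,\fm)$ be a complete local noetherian ring with residue field $k$ and
let $A_n=A/\fm^{n+1}$. Products in this section are over $A$. A \emph{formal
space} $\fM$ is a sequence of proper algebraic spaces $M_n$ over $A_n$ with
$M_{n+1}\otimes A_n=M_n$. It is \emph{algebraizable} if it is the completion of
a proper algebraic space over $A$.

Choose an affine \'etale covering of $M_0$. Its \v{C}ech nerve lifts to a
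simplicial formal scheme $\Spf B^\bullet$, and we let $Y^i=\Spec B^i$. The
rings $B^i$ are excellent. Every structure map $B^i\to B^j$ is the completion
of an \'etale map, hence regular.

A \emph{system} of sheaves, spaces or stacks is a cartesian simplicial object
over $Y^\bullet$. Coherent systems on $Y^\bullet$ are the same as coherent
sheaves on $\fM$. More generally, if $P$ is proper over $A$, then closed
subsystems of $Y^\bullet\times P$ are the same as closed formal subspaces of
$\fM\times P$, by Grothendieck's existence theorem. Reductions, closures and
normalizations commute with regular base change, so they take systems to
systems.

\begin{proposition}\label{P:moishezon}
Let $P$ be a projective $A$-scheme and let
$\Sigma^\bullet\subseteq Y^\bullet\times P$ be a closed subsystem. Assume that
$\Sigma^0\to Y^0$ is surjective and that the corresponding closed subspace
$\Sigma_0\subseteq M_0\times P$ is quasi-finite over $P$. Then $\fM$ is
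algebraizable.
\end{proposition}

\begin{proof}
The hypothesis is inherited by closed formal subspaces. By noetherian
induction, we may assume that all of these, other than $\fM$, are
algebraizable.

Suppose first that $\fM$ has a non-zero coherent ideal $\mathcal{K}$ of square
zero; this case is also treated in~\cite{McQ}. Let $N$ algebraize
$V(\mathcal{K})$ and let $K\in\Coh(N)$ algebraize $\mathcal{K}$. The ideals
$K_n$ of $N\otimes A_n$ in $M_n$ form a system that is pro-isomorphic to
$(K/\fm^{n+1}K)$, by the Artin--Rees lemma. The cotangent complex $L_{N/A}$
lies in $D^-_{\mathrm{coh}}(N)$, so the theorem on formal functions gives
\[
\RHom(L_{N/A},K)=\mathrm{R}\varprojlim\RHom(L_{N/A},K_n).
\]
The algebras $\sO_{M_n}\times_{\sO_{N\otimes A_n}}\sO_N$ are compatible
extensions of $\sO_N$ by the $K_n$. They are therefore induced by a single
extension of $\sO_N$ by $K$, and this algebraizes $\fM$.

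We may now assume that $Y^\bullet$ is reduced. Then $\Sigma^\bullet$ is flat
over a dense open subsystem of $Y^\bullet$. This defines a morphism from that
subsystem to the projective scheme $H\subseteq\mathrm{Hilb}_{P/A}$ given by a
finite set of non-zero Hilbert polynomials. Let $\fM'\subseteq\fM\times H$
correspond to the closure of its graph. If $(y,[D])$ is a geometric point of
$M_0'$, then $D$ is non-empty and $\{y\}\times D\subseteq\Sigma_0$. Since
$\Sigma_0\to P$ is quasi-finite, so is $M_0'\to H$. Hence $\fM'$ carries an
ample line bundle $\sO(1)$.

Let $F$ be the direct image of $\sO(m)$ on $\fM$, where $m$ is so large that
$\fM'\subseteq\mathbb{P}(F)$. The system $F$ is invertible on a dense open
subsystem. Let $\fM''\to\fM$ be the blow-up of the first Fitting ideal
$\mathcal{J}$ of $F$. The strict transform of $F$ is
invertible~\cite[I.5.4]{RG71}. It defines a morphism $\fM''\to\mathbb{P}(F)$,
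which factors through $\fM'$ by density. Thus $\fM''$ is projective over
$\fM'$, and so it is the completion of a projective $A$-scheme $M''$.

The formal subspaces $V(\mathcal{J}^{j+1})$ are algebraizable by induction.
Their algebraizations form a noetherian formal algebraic space
$\mathfrak{C}$, with an ideal of definition $J$. Let $E\subseteq M''$
algebraize the exceptional divisor. The $j$th infinitesimal neighborhood of $E$
is $\Proj\bigoplus_lJ^l/J^{l+j+1}$, since this holds after $\fm$-adic
completion. The completion of $M''$ along $E$ is therefore the formal blow-up
of $\mathfrak{C}$ in $J$, and in particular a formal modification of
$\mathfrak{C}$.

We apply Artin's theorem on contractions~\cite[Thm.~3.1]{Art70},
\cite[Tag 0GIB]{SP}. It gives a unique proper morphism $M''\to M$, to an
algebraic space of finite type over $A$, that is an isomorphism outside the
image of $E$ and completes to the given formal modification. The space $M$ is
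proper, since it is covered by the proper spaces $M''$ and $V(J)$. Both
$M\otimes A_n$ and $M_n$ are contractions of $M''\otimes A_n$ along the same
formal modification. By uniqueness, they are isomorphic, compatibly in $n$.
\end{proof}

For the rest of this section, $M$ is a proper algebraic space over $A$, and
$B^\bullet$ is the completion of the \v{C}ech nerve of an affine \'etale
covering of $M$. The morphisms $Y^i\to M$ are regular and faithfully flat. For
a stack $V$ over $M$ we put $V^\bullet=V\times_MY^\bullet$. A system over
$V^\bullet$ is \emph{algebraic} if it is pulled back from $V$.

\begin{lemma}\label{L:systems}
Let $V$ be an algebraic space, locally of finite type over $M$.
\begin{enumerate}
\item Pull-back to $V^\bullet$ is fully faithful on quasi-coherent sheaves.
  Subsystems, quotients and extensions of algebraic quasi-coherent systems are
  algebraic. In particular, closed and open subsystems of $V^\bullet$ are
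  algebraic.
\item Every system of reduced spaces, finite over $V^\bullet$, is algebraic.
\item Pull-back is fully faithful on \'etale $V$-spaces. Every system of
  finitely presented \'etale $V^\bullet$-spaces is algebraic.
\item Pull-back is fully faithful on finitely presented $V$-spaces.
\end{enumerate}
\end{lemma}

\begin{proof}
By \'etale descent we may assume that $V$ is affine, hence affine over $M$.

(i) Pushing forward to $M$, we are reduced to the case $V=M$. Grothendieck's
existence theorem then identifies quasi-coherent sheaves on $M$ with the
systems that are unions of coherent subsystems. This class is closed under
subsystems and quotients. For extensions, it suffices to consider
$0\to F'\to F\to F''\to0$ with $F''$ coherent and $F'$ a directed union of
coherent subsystems $F'_\alpha$. Choose a coherent subsheaf $E\subseteq F^0$
that maps onto $F''^0$. The two pull-backs of $E$ to $Y^1$ are coherent and
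agree modulo $F'^1$. Hence the two pull-backs of $E+F_\alpha'^0$ agree for
large $\alpha$. These sheaves define coherent subsystems with union $F$.

(ii) Choose an open immersion of $V$ into a proper $M$-space $\overline{V}$.
The normalization of $\overline{V}^\bullet$ in the given system is finite, by
excellence. Coherent systems on $\overline{V}^\bullet$ are algebraic, by
Grothendieck's existence theorem over $A$ and over the $B^i$.

(iii) The graph of a morphism between \'etale spaces is open, so the first
statement follows from (i). For the second, we use noetherian induction and may
assume that $V$ is reduced. The locus over which the given system $W^\bullet$
is finite is a dense open subsystem. It comes from an open immersion
$j\colon V_1\to V$; let $i$ be the inclusion of the complement. The system
$j^*W^\bullet$ is algebraic by (ii), and $i^*W^\bullet$ is algebraic by
induction. Direct images of \'etale sheaves of sets commute with regular base
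change, by Popescu's theorem and smooth base change. Thus $i^*j_*j^*W^\bullet$
is algebraic, and so is the gluing map $i^*W^\bullet\to i^*j_*j^*W^\bullet$.
These data determine $W^\bullet$.

(iv) Faithfulness holds because $Y^0\to M$ is faithfully flat. Given
$W_1^\bullet\to W_2^\bullet$, choose an affine \'etale covering
$W_2'\to W_2$. By (iii), its pull-back to $W_1^\bullet$ is algebraic, so it is
dominated by an affine \'etale covering $W_1'\to W_1$. The morphism
$W_1'^\bullet\to W_2'^\bullet$ is algebraic by (i). The composite
$W_1'\to W_2$ descends to $W_1$ by faithfulness.
\end{proof}

If $V$ is a stack of finite type over $M$, then (i) and (iv) show that
algebraicity can be checked on a smooth presentation of $V$. This applies both
to quasi-coherent systems and to systems of representable $V^\bullet$-stacks of
finite presentation.

\begin{lemma}\label{L:gaga}
Let $\pi\colon Z\to M$ be of finite type. Assume that $Z$ is fundamental
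\'etale-locally on $M$ and that $\pi_*\sO_Z$ is coherent. Then every coherent
system on $Z^\bullet$ is algebraic, and
$\Coh(Z)=\varprojlim\Coh(Z\otimes A_n)$.
\end{lemma}

\begin{proof}
Let $F$ be a coherent system and let $v\colon V\to Z$ be a smooth presentation
with $V$ affine. Then $v$ is affine, so $v_*v^*F=F\otimes v_*\sO_V$ is a
filtered colimit of coherent systems. Since $\pi_*$ preserves coherence, the
direct image of $v^*F$ on $Y^\bullet$ is algebraic. Hence $v^*F$ and $F$ are
algebraic. For the last statement, choose the covering of $M$ such that the
$Z^i$ are fundamental and apply Proposition~\ref{P:complete} to the pairs
$(Z^i,\fm\sO_{Z^i})$.
\end{proof}

\section{The Hilbert stack}

In this section we prove Theorem~\ref{T:A}. The main step is the following
existence theorem, in which flatness plays no role.

\begin{theorem}\label{T:existence}
Let $(A,\fm)$ be a complete local noetherian ring. Let $X$ be a stack of finite
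type over $A$ with separated diagonal and affine stabilizers. For an
$A$-algebra $A'$, let $\mathbf{Q}(A')$ be the category of quasi-finite
representable morphisms $Z\to X\otimes_AA'$ with $Z$ adequately proper over
$A'$. Then $\mathbf{Q}(A)\to\varprojlim\mathbf{Q}(A/\fm^{n+1})$ is an
equivalence.
\end{theorem}

\begin{proof}
Full faithfulness follows from Lemma~\ref{L:gaga} and (F5). Let $(Z_n\to X)$ be
an object of the limit.

\emph{Step 1: the formal moduli space.}
Choose an affine \'etale covering of the adequate moduli space of $Z_0$ over
which $Z_0$ is fundamental. Let $U^\bullet$ be its \v{C}ech nerve and let
$Z_n^i\to Z_n$ be the \'etale morphism determined by $U^i$. By
Proposition~\ref{P:effective}, the $Z_n^i$ come from a complete pair $Z^i$,
whose ideal is $\fm\sO_{Z^i}$ by Nakayama's lemma. Let $B^i=\Gamma(Z^i)$ and
$Y^i=\Spec B^i$. By (F5), the $Z^i$ form a simplicial stack with a morphism
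$q\colon Z^\bullet\to X$. All closed points of $Z^i$ lie in $Z_0^i$. Hence
$Z^i\to X$ is representable, by (F4), and $Z^i\to X\times Y^i$ is quasi-finite.

By (F1), the morphism $U^i\to\Spec B^i/\fm B^i$ is a finite universal
homeomorphism. In particular, $B^i/\fm B^i$ is of finite type over $A/\fm$, and
every structure map $U^j\to U^i$ lifts to the completion $B'$ of an \'etale
$B^i$-algebra. The complete pairs $Z^i\otimes_{B^i}B'$ and $Z^j$ have the same
truncations. By (F5) they are isomorphic, and so $B'=B^j$. As in
Lemma~\ref{L:nil}, we conclude that $\Spf B^\bullet$ is the \v{C}ech nerve of a
covering of a formal space $\fM=(M_n)$, and that $Z^\bullet$ is a system over
$Y^\bullet$.

\emph{Step 2: $\fM$ is algebraizable.}
Call a non-empty reduced closed subsystem of $Z^\bullet$ \emph{integral} if it
is not the union of two smaller closed subsystems. Finitely many integral
subsystems cover $Z^\bullet$. Let $W^\bullet$ be one of them. Every non-empty
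open subsystem of $W^\bullet$ is dense, and the reduced closure $X_1$ of
$q(W^0)$ in $X$ is integral.

Choose a dense open substack $X_1^\circ\subseteq X_1$ that is a gerbe over an
integral affine scheme $P^\circ$, with stabilizers of constant dimension $g$.
Choose an integral projective compactification $P$ of $P^\circ$ over $A$, and
let $X'\subseteq X_1\times P$ be the closure of the graph of $X_1^\circ\to P$.
We apply flatification~\cite[Thm.~I.5.2.2]{RG71} to a smooth presentation of
$X'$. After blowing up $P$ outside $P^\circ$, we may thus assume that $X'\to P$
is flat. Its generic fiber is irreducible of dimension $-g$, so all its fibers
have dimension at most $-g$.

Let $W'^\bullet\subseteq W^\bullet\times P$ be the closure of the graph of
$W^\bullet\cap q^{-1}(X_1^\circ)\to P$. It maps onto $W^\bullet$ and into $X'$.
By (F1), its image $\Sigma^\bullet\subseteq Y^\bullet\times P$ is closed, and
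we give this the reduced structure. The points of $W'^i$ above $X_1^\circ$ have
stabilizers of dimension at most $g$. At these points, the fibers of
$W'^i\to\Sigma^i$ therefore have dimension at least $-g$. Such points are
dense, so by semicontinuity the same bound holds at every point of $W'^i$.

Reducing modulo $\fm$, we obtain a closed substack $W'_0\subseteq Z_0\times P$.
It is quasi-finite and representable over $X'$, and it maps onto
$\Sigma_0\subseteq M_0\times P$ with fibers of dimension at least $-g$. For
every geometric point $y$ of $P$ in the image of $\Sigma_0$, we get
\[
\dim(\Sigma_0)_y-g\leq\dim(W'_0)_y\leq\dim X'_y\leq-g .
\]
Thus $\Sigma_0\to P$ is quasi-finite. Taking the disjoint union of the schemes
$P$ and the systems $\Sigma^\bullet$ over the finitely many $W^\bullet$, we
arrive at the situation of Proposition~\ref{P:moishezon}. Hence $\fM$ is the
completion of a proper algebraic space $M$.

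\emph{Step 3: $Z^\bullet$ is algebraic.}
After refining $U^0$, we may assume that $Y^\bullet$ comes from an affine
\'etale covering of $M$. We show by noetherian induction that every closed
subsystem $W^\bullet\subseteq Z^\bullet$ is algebraic over $X\times M$. Observe
that if $W^\bullet$ comes from $W$, then $W\to M$ satisfies the hypotheses of
Lemma~\ref{L:gaga}. Indeed, they hold after base change to $Y^0$, which is a
limit of smooth $M$-schemes. Fix a smooth presentation $V\to X\times M$ with
$V$ affine, and denote base change to $V$ by a subscript.

Suppose that $W^\bullet$ has a non-zero ideal $K$ of square zero. By induction,
$V(K)$ comes from a stack $\overline{W}$, and $K$ is algebraic by
Lemma~\ref{L:gaga}. An affine \'etale covering of $\overline{W}_V$ lifts
uniquely to an \'etale covering $Q^\bullet\to W_V^\bullet$ by affine schemes.
The direct image of its structure sheaf on $V^\bullet$ is an extension of
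algebraic systems. Hence $Q^\bullet$ is algebraic by
Lemma~\ref{L:systems}~(i). By Lemma~\ref{L:systems}~(iii) and~(iv), so is the
\'etale equivalence relation that defines $W_V^\bullet$. Thus $W^\bullet$ is
algebraic.

Suppose instead that $W^\bullet$ is reduced, and let $\widetilde{W}^\bullet$ be
its normalization. Let $N^\bullet$ be the normalization of $X\times Y^\bullet$
in $\widetilde{W}^\bullet$. It is normal and finite over $X\times Y^\bullet$,
hence algebraic by Lemma~\ref{L:systems}~(ii). The morphism
$\widetilde{W}^i\to N^i$ is quasi-finite, representable and birational. By
Lemma~\ref{L:etale}, it is \'etale after base change to each complete local
ring of $Y^i$, so it is \'etale. By Lemma~\ref{L:systems}~(iii), the system
$\widetilde{W}^\bullet$ is algebraic.

Let $C^\bullet\subseteq W^\bullet$ and
$\widetilde{C}^\bullet\subseteq\widetilde{W}^\bullet$ be defined by the
conductor. The first is algebraic by induction. The second, and the finite
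surjection $\widetilde{C}^\bullet\to C^\bullet$, are algebraic by
Lemma~\ref{L:systems}. The pushout of
$\widetilde{W}_V\leftarrow\widetilde{C}_V\to C_V$ exists as an algebraic
space~\cite[Thm.~38]{Kol12} and commutes with flat base change. Its pull-back
to $Y^\bullet$ is $W_V^\bullet$. This completes the induction.

We have obtained a representable morphism $Z\to X\times M$ with
$Z\times_MY^\bullet=Z^\bullet$. Then $Z$ is adequately proper over $A$ and
$Z\otimes A_n=Z_n$. The morphism $Z\to X$ is quasi-finite along $Z_0$, hence
everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
We first prove (i) when $X$ is of finite type over $S=\Spec\ZZ$. We use Hall's
form of Artin's criterion~\cite[Thm.~A]{Hal17}. It states that a stack over an
excellent scheme is algebraic if it is limit preserving and
$\mathbf{Aff}$-homogeneous, if its objects over complete local noetherian rings
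are equivalent to its formal objects, and if its automorphism, deformation and
obstruction functors over affine schemes of finite type are coherent.

Limit preservation was discussed after Definition~\ref{D:ap}. Flat and finitely
presented families with a representable morphism to $X$ form an
$\mathbf{Aff}$-homogeneous stack~\cite[\S9]{Hal17}. The two conditions that cut
out $\Had_{X/S}$ are insensitive to nilpotent thickenings of the base, by
Lemma~\ref{L:nil}. Hence $\Had_{X/S}$ is $\mathbf{Aff}$-homogeneous. The
condition on formal objects follows from Theorem~\ref{T:existence} and the
local criterion for flatness.

Let $p\colon Z\to T$ be a family with $T$ affine and of finite type. Its
automorphism and deformation functors, and an obstruction theory in two steps,
are computed in~\cite[\S9]{Hal17} from the flatness of $p$ and the
representability of $Z\to X\times T$. Each of these functors has the form
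$N\mapsto\Ext^i_Z(K,p^*N)$, where $K$ is either $L_{Z/X\times T}$ or a coherent
sheaf. They are coherent by Lemma~\ref{L:ext}. Thus $\Had_{X/\ZZ}$ is
algebraic.

For (i) in general, we may assume that $S$ is affine. Adequately proper
morphisms are closed and quasi-compact, so the stacks $\Had_{U/S}$, for
$U\subseteq X$ open and quasi-compact, form an open covering of $\Had_{X/S}$.
We may thus also assume that $X$ is quasi-compact. Then
$X=\varprojlim X_\lambda$, where the $X_\lambda$ are of finite type over $\ZZ$
and the transition maps are affine~\cite[Thm.~A]{Ryd23}. For large $\lambda$,
the stack $X_\lambda$ has separated diagonal~\cite[Thm.~C]{Ryd15} and affine
stabilizers~\cite[Thm.~2.8]{HR15b}.

Let $\mathscr{H}_\lambda\subseteq\Had_{X/S}$ be the open substack where
$Z\to X_\lambda\times T$ is quasi-finite. These substacks cover. Indeed, let
$T$ be the spectrum of a field. The stacks $Z\times_{X_\lambda\times T}Z$ form
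a decreasing family of closed substacks of a noetherian stack, so they
eventually equal $Z\times_{X\times_ST}Z$. From that point on they are
quasi-finite over $Z$, which means that $Z\to X_\lambda\times T$ is
quasi-finite.

The base change of
$\mathscr{H}_\lambda\to\Had_{X_\lambda/\ZZ}\times S$ along a family $Z\to T$ is
the Weil restriction of the affine morphism
$X\times_{X_\lambda\times S}Z\to Z$. This is affine by Corollary~\ref{C:weil}.
Hence $\mathscr{H}_\lambda$ and $\Had_{X/S}$ are algebraic. If $X\to S$ is
locally of finite presentation, then $\Had_{X/S}$ is limit preserving. This
proves (i).

By the discussion after Definition~\ref{D:ap}, the objects of $\Hqf_{X/S}$ are
exactly the objects of $\Had_{X/S}$ for which $Z$ has finite stabilizers. This
is an open condition on $Z$, and $Z\to T$ is closed, which gives (ii).

For (iii), we may work locally on $T$. Let $Z'$ be a family over $T$ and let
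$Z'\to M'$ be as in Definition~\ref{D:ap}. If $X$ has affine diagonal, then
$Z'\to X\times_SM'$ is affine. If $X$ has quasi-finite diagonal, then $Z'$ is
proper over $T$. In both cases $Z'\to X_T=X\times_ST$ is separated, hence
quasi-affine. For a second family $p\colon Z\to T$, the functor
$\Hom_{X_T}(Z,Z')=p_*(Z\times_{X_T}Z')$ is quasi-affine over $T$ by
Corollary~\ref{C:weil}. The functor of isomorphisms is closed in
$\Hom_{X_T}(Z,Z')\times_T\Hom_{X_T}(Z',Z)$, so it is also quasi-affine.
\end{proof}

\begin{remark}[Sharpness]\label{R:sharp}
Theorem~\ref{T:A}~(i) fails if any one of the hypotheses on $X$ is dropped. For
separatedness of the diagonal, an example is given in~\cite[\S5]{HR18}. For the
other two hypotheses, let $S=\Spec k[[t]]$. In each case the truncations $X_n$
are flat and adequately proper, and we show that the formal object given by the
identity maps of the $X_n$ does not come from a family $Z\to X$.

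\emph{Affine stabilizers.} Let $E$ be the identity component of the N\'eron
model of the Tate curve and let $X=BE$. Then $X_n=B\mathbb{G}_m$. The
stabilizers on the generic fiber of $Z$ would be affine subgroups of finite
index in an elliptic curve, which is impossible.

\emph{Quasi-compact diagonal.} Let $\widetilde{X}$ be the regular model of
$\mathbb{G}_m$ whose closed fiber is an infinite chain of projective lines, and
let $X=\widetilde{X}/t^{\ZZ}$. This is an algebraic space and the $X_n$ are
proper curves. The morphism $Z\to X$ would be \'etale, so the generic fiber of
$Z$ would be a smooth proper curve. Every $\ZZ$-torsor on such a curve is
trivial. The curve would thus have an \'etale morphism to $\mathbb{G}_m$, which
is again impossible.
\end{remark}

\end{document}
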